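\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Algorithm}[equation]{Algorithm}
\newtheorem{Example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
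\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ol}{\overline}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Borel Orbits and Weak Order for Arbitrary Spherical Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We parametrize the orbits of a Borel subgroup on an arbitrary complex spherical homogeneous space $G/H$, and we determine their weak order. The answer is stated in terms of a maximal torus and the Weyl group of $H$, the weights of $\fg/\fh$, and the little Weyl group and weight cone of $G/H$, after a standard twist by a character if $H$ is not reductive. Each orbit is determined by a subspace and two Weyl group cosets, and we list the triples that occur. The covering relations are read off from reflections and from the facets of explicit polyhedral cones. This determines the maximal chains and the $\cW$-set of every orbit. The proofs are uniform and use no classification of spherical subgroups.
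\end{abstract}

\section{Introduction}\label{sec: intro}

Let $G$ be a connected complex reductive group, with Borel subgroup $B$ and Weyl group $W$. A normal $G$-variety is spherical if it contains an open $B$-orbit, and in that case the $B$-orbits are finite in number \cite{Bri86,Vin86}. They are partially ordered by the \emph{weak order}: for a simple root $\alpha$ with minimal parabolic subgroup $P_\alpha$, an orbit $Y$ that is not open in $P_\alpha Y$ is covered by the one that is. Comparable orbits lie in the same $G$-orbit, so it suffices to study the poset $\cB(X)$ of $B$-orbits in a homogeneous space $X=G/H$.

The basic problem is to say what this poset is. The Bruhat decomposition does so for parabolic $H$. There are also answers for symmetric subgroups \cite{MO90,RS90}, for subgroups of minimal rank \cite{Res10}, for subgroups of $B$ \cite{Tim94,GP18}, and for various individual families. For general $H$, even a parametrization of the underlying set has been lacking, as noted in \cite{CJW16} and \cite{GP18}.

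In this paper we solve the problem for every spherical subgroup. The solution uses two kinds of standard data:
\begin{enumerate}
\item From $H$: a maximal torus $T_H$, its Weyl group $W_H$, and its weights on $\fg/\fh$. If $H$ is not reductive, we also use a character of a parabolic subgroup containing $H$.
\item From $X$: the little Weyl group $W_X$ and the weight cone $C$. Both are read off from Luna's invariants \cite{Lun01,Tim11}.
\end{enumerate}
We attach to each orbit a \emph{label} $(F,\varphi,\psi)$. Here $F\subseteq\ft^*$ is the span of the weights of the orbit, $\varphi$ places $F$ in the span of $C$ modulo $W_X$, and $\psi$ places $F^\perp$ in $\ft_H$ modulo $W_H$. Theorem~\ref{thm:param} shows that the label determines the orbit and lists the labels. The result is a decomposition
\[
\cB(X)\;\cong\;\coprod_{\fs} W/W_\fs ,
\]
where $\fs$ runs over the $W_H$-classes of subspaces of $\ft_H$ that satisfy one numerical equation, and $W_\fs$ is an explicit subgroup. Theorem~\ref{thm:weak} gives the covering relations in terms of labels.

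One reason to want the weak order is that its maximal chains compute cohomology classes. Brion \cite{Bri01} showed that the Schubert expansion of an $H$-orbit closure in $G/B$ is indexed by its \emph{$\cW$-set}, the set of elements of $W$ spelled by the chains that join it to the open orbit. Can, Joyce and Wyser \cite{CJW16} found the $\cW$-sets for the symmetric subgroups of $\mathrm{GL}_n$, and this work has since been extended to all classical symmetric pairs; see \cite{HMP17,Mar25}. Corollary~\ref{cor:W} determines the $\cW$-sets for all $H$. It describes them by shortest paths in an explicit graph, which is less direct than the inequalities available in type $A$. We work over $\C$ only, and we do not consider the closure order.

The closest earlier results for general $H$ are due to Knop and Ressayre. Knop \cite{Kno95} used the cotangent bundle to construct an action of $W$ on $\cB(X)$, and computed the stabilizer of the open orbit. Ressayre \cite{Res04} proved that the $W$-orbits are separated by conjugacy classes of subtori of $H$, and found the stabilizers in minimal rank for connected $H$. Our index set of subspaces $\fs$ is a numerical form of his invariant, and Section~\ref{sec: covectors} adapts arguments of these two authors. What we add is the separation of individual orbits, the stabilizers in all ranks, and the covering relations. The main tool is a description of the weight cones of torus fixed loci in terms of $C$. It also extends to all spherical spaces the conjugacy theory of Cartan subalgebras of Kostant and Sugiura \cite{Kos55,Sug59} (Theorem~\ref{thm:packets}).

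The paper is arranged as follows. Section~\ref{sec: prelim} collects the known results that we use. The parametrization is stated in Section~\ref{sec: labels} and the weak order in Section~\ref{sec: weak}. Sections~\ref{sec: covectors} and~\ref{sec: cones} construct the labels and show that they separate orbits. The two main theorems are proved in Sections~\ref{sec: admissible} and~\ref{sec: cayley}. Section~\ref{sec: packets} describes what can be computed from $W_X$ and $C$ alone.

\section{Orbit combinatorics}\label{sec: comb}

\subsection{Preliminaries}\label{sec: prelim}

Write $B=TU$, and let $\Phi\supseteq\Phi^+$ be the roots and positive roots. We write $\dot w$ for a representative of $w\in W$, and identify $\fg$ with $\fg^*$ by an invariant form. A vector in a rational subspace $F\subseteq\ft^*$ is \emph{generic} if it lies in no smaller rational subspace. Two rational linear maps on $F$ that agree at a generic vector are equal.

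Let $X=G/H$ be spherical, with base point $x$ and open $B$-orbit $X_0$. We may assume that $T$ contains a maximal torus $T_H$ of $H$, and we put $W_H=N_H(T_H)/C_H(T_H)$. The group $H$ need not be connected. For a character $\chi$ of $T$, let $Q_\chi\supseteq T$ be the parabolic subgroup whose roots satisfy $\pair{\chi}{\alpha^\vee}\le0$. We fix $\chi$ such that
\begin{equation}\label{eq:norm}
H\subseteq\ker(\chi:Q_\chi\to\C^*)\qquad\text{and}\qquad R_u(H)\subseteq R_u(Q_\chi).
\end{equation}
For reductive $H$ take $\chi=0$. In general, \eqref{eq:norm} can be arranged as follows. By the Borel--Tits theorem we may assume that $H\subseteq Q_{\chi_0}$ and $R_u(H)\subseteq R_u(Q_{\chi_0})$ for some $\chi_0$. Replace $G$ by $G\times\C^*$ and $H$ by $\{(h,\chi_0(h)^{-1})\}$, and put $\chi=(\chi_0,1)$. This replaces $X$ by a principal $\C^*$-bundle over it, and changes neither the orbits nor their weak order.

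An \emph{eigenfunction} of weight $\lambda$ is a nonzero function with $f(b^{-1}z)=\lambda(b)f(z)$ for $b\in B$. Let $\Gamma$ be the monoid of weights of the eigenfunctions $f_\gamma\in\C[X]$. The \emph{weight cone} is $C=\R_{\ge0}\Gamma$, and $\fa^*=\C\Gamma$. We call $\dot wf_\gamma$ an \emph{extremal function} of weight $w\gamma$. It is invariant under the root subgroup of $\alpha$ whenever $\pair{w\gamma}{\alpha^\vee}\ge0$.

Let $v$ be an extremal vector of weight $-\chi$ in a simple $G$-module. By \eqref{eq:norm}, the map $X\to Gv$, $gx\mapsto gv$, is affine: its fibre is a homogeneous bundle of affine spaces over a quotient of reductive groups. Hence $X$ is quasi-affine, and the coordinate of $v$ is an extremal function $f^\chi$ of weight $\chi$ such that
\begin{equation}\label{eq:base}
f^\chi(x)\ne0\qquad\text{and}\qquad X_{f^\chi}\text{ is affine}.
\end{equation}
The algebra $\C[X]$ is finitely generated \cite{Kno93}. All closures of subsets of $X$ are taken in $\ol X=\operatorname{Spec}\C[X]$.

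For $y\in Y\in\cB(X)$, let $S_Y$ be the identity component of the image of $B_y$ in $B/U=T$. Put $\fs_Y=\operatorname{Lie}S_Y$ and $F_Y=\fs_Y^\perp$. The \emph{rank} of $Y$ is $\dim F_Y$. Some eigenfunction on $\ol Y$ vanishes on $\ol Y\setminus Y$, so the weights of the eigenfunctions on $\ol Y$ span $F_Y$.

We use the following known results.

\medskip\noindent\textbf{(A) Rank one} \cite{RS90,Kno95}. Let $\alpha$ be simple. The $B$-orbits in $P_\alpha y$ correspond to the orbits on $P_\alpha/B=\mathbb P^1$ of the image of $(P_\alpha)_y$ in $\mathrm{PGL}_2$. There are four types.
\begin{itemize}
\item[$\mathsf G$:] The image is $\mathrm{PGL}_2$. There is one orbit.
\item[$\mathsf U$:] The image has a nontrivial unipotent radical. There is an open orbit and a closed orbit, of equal rank.
\item[$\mathsf T$:] The image is a maximal torus. There is an open orbit, and two closed orbits of rank one less.
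\item[$\mathsf N$:] The image is the normalizer of a maximal torus. There is an open orbit, and one closed orbit of rank one less.
\end{itemize}
We say that $\alpha$ \emph{raises} a closed orbit to the open one. This increases the dimension by one, and every orbit other than $X_0$ is raised by some $\alpha$. Outside type $\mathsf U$, we have $\alpha\in F_Y$ exactly when $Y$ is the open orbit in type $\mathsf T$ or $\mathsf N$. In \emph{Knop's action} of $W$, the reflection $s_\alpha$ exchanges the two orbits of equal rank in types $\mathsf U$ and $\mathsf T$ and fixes all others.

\medskip\noindent\textbf{(B) Local structure} \cite{BLV86}. Let $V$ be an irreducible affine $G$-variety with a dense $B$-orbit, and let $f\in\C[V]$ be an eigenfunction of weight $\gamma$. Let $U'$ be the unipotent group with roots $\pair{\gamma}{\alpha^\vee}>0$, and $M\supseteq T$ the Levi subgroup with roots $\pair{\gamma}{\alpha^\vee}=0$. Then $V_f\cong U'\times V^\flat$ for a closed $M$-stable subvariety $V^\flat$. It has a dense orbit of $B\cap M$, hence a unique closed $M$-orbit. Its weight cone is the sum of $\R\gamma$ and the weight cone of $V$.

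\medskip\noindent\textbf{(C) The invariant moment map} \cite{Kno90}, \cite[\S3]{Kno94}. Define $\mu:T^*X\to\fg^*$ by $\mu(\xi)(a)=-\xi(a\cdot z)$ for $\xi\in T_z^*X$. For $\lambda\in F_Y$ put
\[
\cN_Y(\lambda)=\{\xi\in T^*X|_Y:\ \mu(\xi)\in\lambda+\fu\}.
\]
Thus $\cN_{X_0}(\gamma)$ is the graph of $d\log f_\gamma$. The \emph{little Weyl group} $W_X$ is a reflection group on $\fa^*$ whose elements are induced by elements of $W$. There is a $G$-invariant morphism $\pi:T^*X\to\fa^*/W_X$ such that the pairs $(g\xi,\lambda)$ with $g\in G$ and $\xi\in\cN_{X_0}(\lambda)$ form a dense subset of $\{(\xi,\lambda):\pi(\xi)=[\lambda]\}$. In particular, $\pi(\xi)$ and $\mu(\xi)$ have the same image in $\ft^*/W$.

\medskip\noindent\textbf{(D) The open orbit} \cite[Theorem 6.2]{Kno95}. If $\fa^*$ contains all roots, then the stabilizer of $X_0$ in Knop's action is $W_X$, and so is generated by reflections in roots.

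\subsection{Labels}\label{sec: labels}

\begin{Definition}
A \emph{label} is a triple $\Lambda=(F,\varphi,\psi)$, where $F\subseteq\ft^*$ is a rational subspace and
\[
\varphi:F\to\fa^*/W_X,\qquad \psi:F^\perp\to\ft_H/W_H
\]
are maps induced by elements $w,w'\in W$ with $wF\subseteq\fa^*$ and $w'F^\perp\subseteq\ft_H$. We write $\varphi=[w]$ and $\psi=[w']$. The group $W$ acts on labels by $v\Lambda=(vF,\varphi\circ v^{-1},\psi\circ v^{-1})$.
\end{Definition}

Two elements of $W$ induce the same $\varphi$ exactly when their restrictions to $F$ differ by an element of $W_X$, and similarly for $\psi$. So a label is a subspace together with two cosets.

For $\fs\subseteq\ft$, let $\Phi_\fs$ be the set of roots that vanish on $\fs$.

\begin{Definition}
The Lie algebra $\fs$ of a subtorus of $T_H$ is \emph{admissible} if
\begin{equation}\label{eq:adm}
\dim(\fg/\fh)^{\fs}=\tfrac12|\Phi_\fs|+\dim\ft-\dim\fs .
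\end{equation}
\end{Definition}

The left side counts the weights of $\fg/\fh$ that vanish on $\fs$. We will see that an admissible subspace is an intersection of kernels of such weights, so only finitely many subspaces need to be tested.

\begin{Algorithm}\label{alg}
Let $\fs$ be admissible. Choose admissible subspaces $\ft_H=\fs_0\supset\fs_1\supset\dots\supset\fs_k=\fs$, each a hyperplane in the previous one. Choose a generic real vector $\lambda_0\in\ft_H^\perp$ close to $\chi$, and put $\Pi_0=\{\alpha\in\Phi:\pair{\lambda_0}{\alpha^\vee}>0\}$. For $i=1,\dots,k$ define a linear form on $\fs_{i-1}$ by
\[
\beta_i(a)=\sum_{\alpha\in\Pi_{i-1}\cap\Phi_{\fs_i}}\alpha(a)\;-\;\operatorname{tr}\big(a\mid(\fg/\fh)^{\fs_i}\big).
\]
If $\beta_i=0$, replace it by any rational form with kernel $\fs_i$. Put
\[
\Pi_i=\Pi_{i-1}\cup\{\alpha\in\Phi:\ \alpha^\vee\in\fs_{i-1},\ \beta_i(\alpha^\vee)>0\}.
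\]
Finally, choose $w\in W$ with $w\Pi_k\subseteq\Phi^+$, and output $\Lambda_\fs=(\fs^\perp,[w],[1])$.
\end{Algorithm}

Our first main theorem is proved in Section~\ref{sec: admissible}.

\begin{Theorem}\label{thm:param}
All the choices in Algorithm~\ref{alg} can be made, and $\Lambda_\fs$ is a label. Its $W$-orbit depends only on the $W_H$-orbit of $\fs$. There is a bijection
\[
\cB(X)\longrightarrow\cL:=\coprod_{\fs}W\Lambda_\fs,\qquad Y\longmapsto(F_Y,\varphi_Y,\psi_Y),
\]
where $\fs$ runs over the admissible subspaces modulo $W_H$. It is equivariant for Knop's action. Hence $\cB(X)\cong\coprod_\fs W/W_\fs$, where $W_\fs$ consists of all $v\in W$ such that
\begin{enumerate}
\item $v$ preserves $\fs$, and agrees on $\fs$ with an element of $W_H$;
\item $wvw^{-1}$ agrees on $w\fs^\perp$ with an element of $W_X$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
If $\fa^*=\ft^*$ and $W_X=W$, then $\varphi$ carries no information and Algorithm~\ref{alg} is not needed. For symmetric $H$, the admissible subspaces are the compact parts of the Cartan subalgebras of the corresponding real form, and $W_\fs$ plays the role of the real Weyl group.
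\end{Remark}

\begin{Example}\label{ex:count}
The first three cases recover known answers.
\begin{enumerate}
\item For $\mathrm{GL}_n/\mathrm O_n$, the admissible subspaces are conjugate to $\{(a_1,-a_1,\dots,a_k,-a_k,0,\dots,0)\}$. Both sides of \eqref{eq:adm} equal $k+\binom{n-2k+1}{2}$. The group $W_\fs$ is the centralizer of $(1,2)\cdots(2k-1,2k)$, so the orbits correspond to involutions.
\item For $(\mathrm{GL}_n\times\mathrm{GL}_{n+1})/\mathrm{GL}_n$, they are the coordinate subspaces of $\ft_H$. In dimension $k$ we get $W_\fs=S_k\times S_{n-k}\times S_{n+1-k}$. The orbits correspond to rook placements on an $n\times(n+1)$ board, as in \cite{FGT23}.
\item For $H=T[U,U]$, they are the kernels of the sets $I$ of simple roots, and $W_\fs=W_I$. The orbits correspond to the faces of the permutohedron, as in \cite{Tim94,GP18}.
\item For $\mathrm{Spin}_9/\mathrm{Spin}_7$ we have $\ft_H=\{a_1+a_2+a_3+a_4=0\}$ and $W_H=S_4\times\{\pm1\}$. The weights of $\fg/\fh$ are $0$, the eight $\pm e_i$, and the six $e_i+e_j$. The group $W_X$ changes the signs of $e_1$ and $e_2+e_3+e_4$. The admissible classes are $\ft_H$ and $\ft_H\cap\ker e_1$, with $|W_\fs|=48$ and $24$. So there are $8+16=24$ orbits.
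\end{enumerate}
\end{Example}

\subsection{Weak Order}\label{sec: weak}

Let $\Lambda=(F,\varphi,\psi)\in\cL$. A root $\alpha$ is \emph{real} for $\Lambda$ if $\alpha\in F$ and $\varphi\circ s_\alpha=\varphi$. Put
\[
R(\Lambda)=\{\lambda\in F_\R:\ \varphi(\lambda)\in[C]\}.
\]
If $\varphi=[w]$, this is $F_\R\cap w^{-1}W_XC$. Let $\cD(\Lambda)$ be the closure of the set of generic $\lambda\in R(\Lambda)$ with $\pair{\lambda}{\alpha^\vee}>0$ for all positive real roots $\alpha$. We will see that $\cD(\Lambda)$ is a convex polyhedral cone that spans $F$.

\begin{Definition}\label{def:graph}
Let $\alpha$ be a simple root. A hyperplane $F'\subset F$ is an \emph{$\alpha$-wall} of $\Lambda$ if $\alpha$ is real for $\Lambda$, and $F'$ or $s_\alpha F'$ is spanned by a facet of $\cD(\Lambda)$ whose inward normal is positive on $\alpha$. We make $\cL$ into a graph with two kinds of edges marked $\alpha$.
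\begin{enumerate}
\item A \emph{Cayley edge} goes from $\Lambda'=(F',\varphi',\psi')$ to $\Lambda$ if $F'$ is an $\alpha$-wall of $\Lambda$, $\varphi'=\varphi|_{F'}$, and $\psi=\psi'|_{F^\perp}$. It is \emph{double} if $s_\alpha\Lambda'=\Lambda'$.
\item A \emph{plain edge} joins $\Lambda$ and $s_\alpha\Lambda$ if they are distinct and no Cayley edge marked $\alpha$ starts at $\Lambda$.
\end{enumerate}
\end{Definition}

Our second main theorem is proved in Section~\ref{sec: cayley}.

\begin{Theorem}\label{thm:weak}
Under the bijection of Theorem~\ref{thm:param}, the plain edges are the covering relations of type $\mathsf U$, the single Cayley edges are those of type $\mathsf T$, and the double Cayley edges are those of type $\mathsf N$. The open orbit has the only label $\Lambda_{\rm open}\in\cL$ with $(F,\varphi)=(\fa^*,[1])$. The codimension of an orbit is the distance from its label to $\Lambda_{\rm open}$ in the underlying undirected graph, and this orients every edge.
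\end{Theorem}

Following the conventions of \cite{CJW16}, let $\cW(Y)$ be the set of products $s_{\alpha_\ell}\cdots s_{\alpha_1}$ taken over all chains $X_0=Y_0,Y_1,\dots,Y_\ell=Y$ in which $\alpha_i$ raises $Y_i$ to $Y_{i-1}$. By \cite{Bri01}, these words are reduced, and the number $N(w)$ of steps of type $\mathsf N$ depends only on $Y$ and the product $w$. Moreover, the corresponding $H$-orbit closure in $G/B$ has class $\sum_{w\in\cW(Y)}2^{N(w)}[X^{w^{-1}}]$, where $X^u$ is the Schubert variety of codimension $\ell(u)$. Theorem~\ref{thm:weak} computes every term.

\begin{Corollary}\label{cor:W}
The set $\cW(Y)$ consists of the products $s_{\alpha_\ell}\cdots s_{\alpha_1}$, where $\alpha_1,\dots,\alpha_\ell$ are the marks along a shortest path in $\cL$ from $\Lambda_{\rm open}$ to the label of $Y$. The exponent $N(w)$ is the number of double edges on the path.
\end{Corollary}

\begin{Example}
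For $\mathrm{GL}_n/\mathrm O_n$, the label of an involution $z$ has $F$ equal to the fixed space of $z$. The real roots are the $e_i-e_j$ with $i$ and $j$ fixed by $z$, and $\cD$ is their dominant chamber in $F_\R$. When $z$ fixes $i$ and $i+1$, a double Cayley edge goes from $s_iz$ to $z$. The plain edges join $z$ to $s_izs_i$. This is the poset of involutions studied in \cite{CJW16}.
\end{Example}

\begin{Example}
Let $H=\mathrm{SL}_2$ be diagonal in $G=\mathrm{SL}_2^3$, and use the coordinates $\lambda_i=\pair{\lambda}{\alpha_i^\vee}$. Here $W_X=W$, and $C$ is defined by the triangle inequalities. The admissible subspaces are $0$ and $\ft_H$. Besides $\Lambda_{\rm open}$ there are four labels, with subspaces
\[
F_0=\{\lambda_1+\lambda_2+\lambda_3=0\},\qquad F_i=\{\lambda_i=\lambda_j+\lambda_k\}\quad(\{i,j,k\}=\{1,2,3\}).
\]
The facets of $\cD(\Lambda_{\rm open})=C$ span $F_1,F_2,F_3$, and the $\alpha_j$-walls are the $F_i$ with $i\notin\{0,j\}$. A plain edge marked $\alpha_i$ joins $F_i$ to $F_0$. So the closed orbit has $\cW$-set $\{s_1s_2,s_1s_3,s_2s_3\}$.
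\end{Example}

\subsection{Fixed Points and Covectors}\label{sec: covectors}

Let $S\subseteq T$ be a subtorus with Lie algebra $\fs$. We write $L=C_G(S)$, with roots $\Phi_\fs$, Weyl group $W_L$ and Borel subgroup $B_L=TU_L$. An orbit $Y$ meets $X^S$ exactly when $S\subseteq S_Y$. The following lemma is essentially contained in \cite{Res04}.

\begin{Lemma}\label{lem:fixed}
Let $Z$ be a connected component of $X^S$.
\begin{enumerate}
\item $Z$ is an $L$-orbit. If $Y$ meets $Z$, then $Y^S$ is a single $B_L$-orbit in $Z$, and it has the same torus $S_Y$ as $Y$. In particular, $Z$ is a quasi-affine spherical $L$-variety.
\item $Z$ meets an orbit $Y$ with $S_Y=S$ if and only if $\dim Z=\frac12|\Phi_\fs|+\dim\fs^\perp$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The tangent space of $X^S$ at $z$ is $(\fg/\fg_z)^S=\fl\cdot z$, so the components of $X^S$ are $L$-orbits. Suppose that $y$ and $by$ are fixed by $S$. Then $S$ and $b^{-1}Sb$ are subtori of $B_y$ with the same image in $B/U$, so they are conjugate under $U_y$. Hence $b\in B_LB_y$. A maximal torus of $B_y$ containing $S$ lies in $B_L$, and (1) follows.

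If the equality in (2) holds, then the stabilizers in the open $B_L$-orbit have identity component $S$. Conversely, suppose that $S_Y=S$. The open $B_L$-orbit has maximal rank, so its weights span $\fs^\perp$. This space contains the roots of $L$, so $\ol Z$ has an eigenfunction $f$ whose weight is regular for $L$. By (B), $\ol Z_f$ is the product of $U_L$ and a toric variety of dimension $\dim\fs^\perp$.
\end{proof}

We now define the label of $Y$. Take $y\in Y$ fixed by $S_Y$, and write $y=gx$ with $g^{-1}S_Yg\subseteq T_H$. Put
\[
\psi_Y(a)=[\Ad(g^{-1})a]\qquad(a\in\fs_Y).
\]
Recall that two homomorphisms from a torus to $T_H$ are conjugate under $W_H$ if they are conjugate under $H$, and likewise for $T\subseteq G$. It follows that $\psi_Y$ is well defined and is induced by an element of $W$. It also follows that, for $S\subseteq S_Y\cap S_{Y'}$,
\begin{equation}\label{eq:star}
Y\text{ and }Y'\text{ meet the same component of }X^S\iff\psi_Y|_\fs=\psi_{Y'}|_\fs .
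\end{equation}
Indeed, both sides say that $g'\in LgH$.

For $\lambda\in F_Y$, the set $\cN_Y(\lambda)$ is a bundle of affine spaces over $Y$. By (C), $\pi$ maps it into the finite fibre of $\fa^*/W_X\to\ft^*/W$ over the class of $\lambda$. So $\pi$ is constant on $\cN_Y(\lambda)$, and we call the value $\varphi_Y(\lambda)$. The union $\cN_Y$ of the sets $\cN_Y(\lambda)$ is a vector bundle over $Y$, hence irreducible. Therefore $\varphi_Y=[w]$ for a single $w\in W$.

A \emph{marked covector} of $Y$ is a covector $\xi\in T^*X|_Y$ that is fixed by $S_Y$ and for which $\mu(\xi)$ is a generic vector of $F_Y$.

\begin{Lemma}\label{lem:action}
Every generic $\lambda\in F_Y$ is the moment of a marked covector of $Y$. For $w\in W$, the element $\dot w$ carries the marked covectors of $Y$ to those of $wY$, where $W$ acts by Knop's action. In particular, labels are $W$-equivariant.
\end{Lemma}

\begin{proof}
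Put $S=S_Y$ and $F=F_Y$, and let $Z$ be the component of $X^S$ that meets $Y$. The $S$-fixed covectors over $Z$ form $T^*Z$, and their moments lie in $\fl$. Let $\Sigma\subseteq T^*Z$ be the set where $\mu$ lies in $F$ and is regular for $L$. Then $L\times^{N_L(T)}\Sigma$ is an open subset of $T^*Z$. By Lemma~\ref{lem:fixed}, $\Sigma$ is smooth of pure dimension $2\dim Z-|\Phi_\fs|=2\dim F$.

For a $B_L$-orbit $O\subseteq Z$, the covectors in $T^*Z|_O$ whose moment vanishes on $\fu_L$ form a vector bundle of dimension $\dim Z+\operatorname{rank}O$. The $\ft^*$-parts of their moments fill $F_O$. The subset where this part is regular for $L$ is $U_L\times\Sigma|_O$. This proves the first claim, and shows that $\Sigma|_O$ is empty or irreducible of dimension $\dim F+\operatorname{rank}O$. So the connected components of $\Sigma$ correspond to the orbits $O$ of rank $\dim F$, and the points with generic moment in a component lie over the corresponding orbit. Thus $\cB(X)$ is in bijection with the triples ($S$, $Z$, component of $\Sigma$). The group $N_G(T)/T$ permutes these triples. This defines an action of $W$ with the stated effect on marked covectors, and it is clear that labels are equivariant for it.

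We compare it with Knop's action. Let $\alpha$ be simple, and let $\xi$ be a marked covector over $y\in Y$ with moment $\lambda$. The orbit $B\dot s_\alpha y$ lies in $P_\alpha Y$ and has the rank of $Y$. So we need only show that it differs from $Y$ when $Y$ is one of two orbits of equal rank in $P_\alpha Y$. Let $A$ be the image of $(P_\alpha)_y$ in $\mathrm{PGL}_2$. We must show that the two $T$-fixed points of $P_\alpha/B$ lie in different $A$-orbits. If $\alpha\notin F$, then $A$ is the image of $T$ or a Borel subgroup containing it, and this is clear. If $\alpha\in F$, the type is $\mathsf U$ and $\pair{\lambda}{\alpha^\vee}\neq0$. Since $\lambda$ annihilates $\fg_y$, the nilpotent line in $\operatorname{Lie}A$ is orthogonal to $\alpha^\vee$, so it is a root space. Hence $A$ fixes one of the two points.
\end{proof}

If $Z$ is a component of $X^S$ for any subtorus $S$, then an orbit $Y$ meeting $Z$ has the same marked covectors as $Y\cap Z$. So the action of $W_L$ on these orbits is Knop's action for the $L$-variety $Z$. The next lemma also applies to $Z$, with the simple roots of $L$.

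\begin{Lemma}\label{lem:sl2}
Let $Y$ be open in $P_\alpha Y$, and let $f\in\C[\ol Y]$ be an eigenfunction of weight $\lambda$. Put $m=\pair{\lambda}{\alpha^\vee}$.
\begin{enumerate}
\item In type $\mathsf U$, with closed orbit $Y'$, the function $\dot s_\alpha f$ restricts to an eigenfunction on $\ol{Y'}$ of weight $s_\alpha\lambda$. If $m>0$, then $f$ vanishes on $Y'$. The coroot $\alpha^\vee$ vanishes neither on $F_Y$ nor on $F_{Y'}$.
\item In type $\mathsf T$ or $\mathsf N$, either $f$ is nonzero on one of the closed orbits, or $m>0$ and $\ol Y$ has an eigenfunction of weight $2\lambda-2\alpha$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The function $f$ generates a simple $P_\alpha$-module of dimension $m+1$. Evaluation gives an equivariant map $c$ from $P_\alpha Y$ to nonzero binary forms of degree $m$. We have $f(z)=0$ exactly when the $B$-fixed point of $\mathbb P^1$ is a root of $c(z)$. The stabilizer of $z$ permutes the roots of $c(z)$.

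In type $\mathsf U$ the form $c(z)$ is therefore an $m$th power, and for $z\in Y'$ its root is the $B$-fixed point. So on $Y'$ the lowest weight vector $\dot s_\alpha f$ is nonzero and all other weight vectors vanish. This proves the first two claims of (1). If $f$ is chosen to vanish on $Y'$, then $m\ne0$. Since $F_{Y'}=s_\alpha F_Y$, the third claim follows.

In (2), if $m=0$ then $f$ has no zero on $P_\alpha Y$. Let $m>0$. If $c(z)$ is an $m$th power, then the stabilizer fixes a point of $\mathbb P^1$. The type is then $\mathsf T$, and $f$ vanishes on only one of the two closed orbits. Otherwise the Hessian of $c(z)$ is nonzero, and its leading coefficient is an eigenfunction of weight $2\lambda-2\alpha$.
\end{proof}

\subsection{Weight Cones}\label{sec: cones}

Write $R_Y$ and $\cD_Y$ for the sets attached in Section~\ref{sec: weak} to the label of $Y$. If $\varphi_Y(\lambda)=[\nu]$ with $\nu\in C$, then $\nu$ is the dominant $W$-conjugate of $\lambda$. In the next two lemmas $S=S_Y$, $F=F_Y$ and $O=Y^S$. Let $\cK(O)$ be the closed convex cone spanned by the weights of the $B_L$-eigenfunctions on $\ol O$. It spans $F$. When $O$ is open in $Z$ we also write $\cK(Z)$; this cone is polyhedral.

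The first lemma uses the shifting trick from the theory of moment polytopes \cite{Bri87}.

\begin{Lemma}\label{lem:KN}
We have $\cK(O)\subseteq R_Y$. In particular, $R_Y$ contains generic vectors.
\end{Lemma}

\begin{proof}
Let $f\in\C[\ol O]$ be an eigenfunction of weight $\lambda$. Since $R_Y$ is closed and stable under positive scaling, we may assume that $f$ vanishes on $\ol O\setminus O$. Embed $\ol X$ in a $G$-module. Give all $G$-modules Hermitian forms $(\cdot,\cdot)$ invariant under a maximal compact subgroup that contains the compact form of $T$.

The function $|f(z)|^2e^{-\|z\|^2}$ attains its maximum on $\ol O$ at a point $y\in O$. Differentiating gives $(ay,y)=-\lambda(a)$ for $a\in\fb_L$. Taking adjoints, $(ay,y)=0$ for all root vectors $a$ of $L$. The same holds for the other root vectors, because $y$ is fixed by $S$. So the covector $\xi=(\cdot,y)\in T^*_yX$ has $\mu(\xi)=\lambda$, and $\varphi_Y(\lambda)=\pi(\xi)$.

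Let $v$ be a unit extremal vector of weight $\lambda$ in a simple module. Then $(ay,y)+(av,v)=0$ for all $a\in\fg$, so the $G$-orbit of the pair $(y,v)$ is closed \cite{KN79}. Hence some invariant polynomial $I$, homogeneous of degree $n>0$ in the second variable, has $I(y,v)\neq0$. Now $I(\cdot,v)$ is an extremal function of weight $n\lambda$ that is nonzero at $y$. Thus, if $\nu=w\lambda$ is dominant, then $\nu\in C$ and $f_{n\nu}(\dot wy)\ne0$. The covectors $\dot w\xi$ and $\frac1n\,d\log f_{n\nu}$ at $\dot wy$ both lie in $\cN_{B\dot wy}(\nu)$, so they have the same image under $\pi$. The second has image $[\nu]$, by continuity from $X_0$.
\end{proof}

The second lemma is a converse. Its residue argument is familiar from the study of logarithmic conormal spaces \cite{BMM02}.

\begin{Lemma}\label{lem:arc}
Let $\xi$ be a marked covector over $y\in Y$ with moment $\lambda\in R_Y$. Let $w\lambda$ be dominant, and let $\cF$ be the face of $C$ that has $w\lambda$ in its relative interior. Then $\cF$ spans $wF$, and $\dot w^{-1}f_\gamma$ is nonzero at $y$ for every $\gamma\in\Gamma\cap\cF$. If $\gamma$ is in the relative interior of $\cF$, then $w^{-1}\gamma$ and $\lambda$ have the same sign on every coroot.
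\end{Lemma}

\begin{proof}
The last claim holds because $C$ consists of dominant weights. By Lemma~\ref{lem:action} we may assume that $w=1$, so that $\lambda\in C$ and $\pi(\xi)=[\lambda]$.

Let $\mathcal E\subseteq T^*X\times\fa^*$ be the closure of the set of pairs $(\eta,\kappa)$ with $\eta\in\cN_{X_0}(\kappa)$. It is $B$-stable, so $G\mathcal E$ is closed. By (C), $(g\xi,\lambda)\in\mathcal E$ for some $g\in G$. Choose a holomorphic arc $(\eta(t),\kappa(t))$ in $\mathcal E$ with this value at $t=0$, whose base point $z(t)$ lies in $X_0$ for $t\ne0$. The map $\gamma\mapsto\operatorname{ord}_{t=0}f_\gamma(z(t))$ extends to a linear form $\omega$ on $\fa^*$, and $\omega\ge0$ on $C$. Let $\gamma_j\in\Gamma$ form a basis of $\fa^*$, and write $\kappa(t)=\sum_j\kappa_j(t)\gamma_j$. Then
\[
\eta(t)\big(z'(t)\big)=\sum_j\kappa_j(t)\,\frac{d}{dt}\log f_{\gamma_j}(z(t)).
\]
The left side is holomorphic at $0$, and the right side has residue $\omega(\lambda)$. So $\omega(\lambda)=0$, and $\omega$ vanishes on $\cF$. Thus $f_\gamma(gy)\neq0$ for all $\gamma\in\Gamma\cap\cF$.

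The moment $g\lambda$ of $g\xi$ is a semisimple element of $\lambda+\fu$, so it is $U$-conjugate to $\lambda$. Hence $g\in U\,C_G(\lambda)$. The coroots of $C_G(\lambda)$ vanish on $\cF$, so this group preserves the line $\C f_\gamma$. Therefore $f_\gamma(y)\ne0$. Since $S$ fixes $y$, this gives $\cF\subseteq F$. Since $\cF$ contains the generic vector $\lambda$, it spans $F$.
\end{proof}

\begin{Proposition}\label{prop:packet}
Let $S\subseteq T$ be any subtorus, and let $Z$ be a component of $X^S$. Suppose that $Y_1$ and $Y_2$ meet $Z$ and have the same pair $(F,\varphi)$. Then $Y_2=uY_1$ for some $u\in W_L$ that fixes $F$ pointwise.
\end{Proposition}

\begin{proof}
Let $S'=S_{Y_1}=S_{Y_2}$. By Lemma~\ref{lem:KN}, $R_{Y_1}=R_{Y_2}$ contains a generic vector $\lambda$. After translating everything by an element of $W$, we may assume that $\lambda\in C$. Choose marked covectors $\xi_i$ of $Y_i$ with moment $\lambda$. Their base points $y_i$ lie in $Z$. Let $\cF$ be as in Lemma~\ref{lem:arc}, and let $f=f_\gamma$ with $\gamma$ in the relative interior of $\cF$. Then $f(y_i)\ne0$. Apply (B) to the $L$-variety $\ol Z$, so that $\ol Z_f=U'\times Z^\flat$. The coroots of the Levi subgroup $M$ vanish on $F$. The projections $y_i^\flat\in Z^\flat$ are fixed by $S'$.

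The functions $f_\kappa$ with $\kappa\in\Gamma\cap\cF$ divide a power of $f$, so they are invertible on $Z^\flat$. They give an $M$-equivariant map from $Z^\flat$ onto a torus $M/M_1$. As $\cF$ spans $F$, the torus $S'$ is maximal in the reductive group $M_1$. In an affine variety, the orbit of a point fixed by a maximal torus is closed. So $M_1y_i^\flat$ is closed in its fibre, and $My_i^\flat$ is closed in $Z^\flat$. There is only one closed orbit, so $y_2^\flat=my_1^\flat$ for some $m\in M$.

Both $S'$ and $mS'm^{-1}$ are maximal tori in the stabilizer of $y_2^\flat$, so we may choose $m$ to normalize $S'$. Since $\operatorname{Lie}S'$ contains the coroots of $M$, we have $C_M(S')=T$. Hence $m=\dot u$ for an element $u$ of the Weyl group of $M$, and $u$ fixes $F$ pointwise. Finally $my_1\in U'y_2\subseteq Y_2$, so $uY_1=Y_2$ by Lemma~\ref{lem:action}.
\end{proof}

\begin{Corollary}\label{cor:inj}
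An orbit is determined by its label.
\end{Corollary}

\begin{proof}
Take $S=S_Y$. By \eqref{eq:star}, two orbits with the same label meet the same component of $X^S$. Now $F$ contains the roots of $L$, so the element $u$ of Proposition~\ref{prop:packet} is trivial.
\end{proof}

It follows that $\alpha$ is real for the label of $Y$ if and only if $\alpha\in F_Y$ and $s_\alpha Y=Y$.

\begin{Lemma}\label{lem:cone}
Let $S=S_Y$ and $O=Y^S$. Let $Z$ be the component of $X^S$ containing $O$, and let $Y_Z$ be the orbit that contains the open $B_L$-orbit of $Z$.
\begin{enumerate}
\item If $\lambda\in R_Y$ is generic and $u\in W_L$ makes $u\lambda$ dominant for $L$, then $uY=Y_Z$ and $u\lambda\in\cK(Z)$.
\item $\cD_Y=u^{-1}\cK(Z)$ for some $u\in W_L$ with $uY=Y_Z$.
\item Every rational point of $\cD_Y$ has a positive multiple that is the weight of an eigenfunction on $\ol O$.
\end{enumerate}
\end{Lemma}

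\begin{proof}
(1) We may assume that $u=1$. The extremal functions of Lemma~\ref{lem:arc} then have weights dominant for $L$, so they restrict to eigenfunctions on $\ol Z$. Hence $\lambda\in\cK(Z)$. These functions are nonzero on $O$, and one of them has a weight that is regular for $L$. Since $O$ has maximal rank in $Z$, a simple root of $L$ could raise it only in type $\mathsf U$. Lemma~\ref{lem:sl2}(1) excludes this, so $O$ is open in $Z$.

(2) By (1) and Lemma~\ref{lem:KN}, the generic vectors of $R_Y$ are those of the cones $u^{-1}\cK(Z)$ with $uY=Y_Z$. These elements $u$ form a coset of the stabilizer of $Y$ in $W_L$. By (D) applied to $Z$, that stabilizer is generated by the reflections in the real roots of $Y$, so it permutes their chambers simply transitively. Each cone $u^{-1}\cK(Z)$ lies in a Weyl chamber of $L$. So exactly one of the cones lies in the dominant chamber of the real roots.

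(3) We use induction on the codimension of $O$ in $Z$. If $O$ is open, the claim follows from (2). Otherwise a simple root $\beta$ of $L$ raises $O$ in type $\mathsf U$ to $s_\beta Y\cap Z$. The root $\beta$ is not real, and $s_\beta$ permutes the other positive roots of $L$. So $\cD_Y=s_\beta\cD_{s_\beta Y}$, and Lemma~\ref{lem:sl2}(1) completes the induction.
\end{proof}

\subsection{Admissible Subspaces}\label{sec: admissible}

For a subtorus $S\subseteq T_H$ put $Z_\fs=Lx$. Its tangent space at $x$ is $(\fg/\fh)^\fs$. By Lemma~\ref{lem:fixed}, $\fs$ is admissible exactly when $Z_\fs$ meets an orbit $Y$ with $S_Y=S$. In that case a subtorus of $T_H$ that acts trivially on $(\fg/\fh)^\fs$ acts trivially on $Z_\fs$, and so lies in $S$. Thus $\fs$ is an intersection of kernels of weights of $\fg/\fh$.

For admissible $\fs$, let $\Omega_\fs=W_L\cK(Z_\fs)$. This set does not depend on the Borel subgroup of $L$ containing $T$ that is used to define it. By Lemmas~\ref{lem:action} and~\ref{lem:KN}, every generic $\lambda\in\Omega_\fs$ lies in $R_Y$ for some $Y$ that meets $Z_\fs$ and has $\fs_Y=\fs$. If $w\lambda$ is dominant, then $\varphi_Y(\lambda)=[w\lambda]$. Since $\lambda$ is generic,
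\begin{equation}\label{eq:label}
\text{the label of $Y$ is }(\fs^\perp,[w],[1]).
\end{equation}
So we need to find one generic vector in each $\Omega_\fs$.

\begin{Lemma}\label{lem:start}
The subspace $\ft_H$ is admissible, and $\Omega_{\ft_H}$ contains a neighborhood of $\chi$ in $(\ft_H^\perp)_\R$.
\end{Lemma}

\begin{proof}
The orbit $Bx$ has torus $T_H$, so $\ft_H$ is admissible. Let $Z=Z_{\ft_H}$ and $f=f^\chi$, and choose a Borel subgroup of $L$ for which $\chi$ is dominant. By \eqref{eq:base} we have $\ol X_f=X_f$. Since $Z$ is closed in $X$, it follows that $\ol Z_f=Z_f$. Write $Z_f=U'\times Z^\flat$ as in (B).

The stabilizer in $M$ of a point of the closed orbit of $Z^\flat$ is reductive. It is conjugate into $H$, so the central torus $T_H$ is a maximal torus of it, and hence is its identity component. So the closed orbit has dimension $\dim M-\dim T_H$. On the other hand, by admissibility $\dim Z^\flat$ is the dimension of a Borel subgroup of $M$ minus $\dim T_H$. Therefore $M=T$ and $Z^\flat$ is a single $T$-orbit. Its weight cone $\cK(Z)+\R\chi$ is then all of $(\ft_H^\perp)_\R$, so $\chi$ is an interior point of $\cK(Z)$.
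\end{proof}

\begin{Lemma}\label{lem:step}
Let $\fs\subset\fs'$ be admissible, with $\fs$ a hyperplane in $\fs'$. Let $\lambda'\in\Omega_{\fs'}$ be generic, and define a form on $\fs'$ by
\[
\beta(a)=\sum_{\alpha\in\Phi_\fs,\ \pair{\lambda'}{\alpha^\vee}>0}\alpha(a)\;-\;\operatorname{tr}\big(a\mid(\fg/\fh)^\fs\big).
\]
If $\beta\ne0$, then $\Omega_\fs$ contains every real $\lambda\in\fs^\perp$ near $\lambda'$ for which $\lambda|_{\fs'}$ is a positive multiple of $\beta$. If $\beta=0$, it contains every real $\lambda\in\fs^\perp$ near $\lambda'$.
\end{Lemma}

\begin{proof}
Put $F=\fs^\perp$, $F'=\fs'^\perp$ and $Z=Z_\fs$, and choose a Borel subgroup of $L$ for which $\lambda'$ is dominant. Lemma~\ref{lem:arc} gives a point $y\in Z_{\fs'}\subseteq Z$ and extremal functions that are nonzero at $y$. Their weights span a cone $\cF'$ that is a neighborhood of $\lambda'$ in $F'_\R$. They restrict to eigenfunctions on $\ol Z$, so $\cF'\subseteq\cK(Z)$. Near $\lambda'$, the cone $\cK(Z)$ therefore coincides with $\cK(Z)+F'_\R$, which contains at least one of the two sides of the hyperplane $F'_\R$ in $F_\R$.

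If a coroot of $L$ vanishes on $F'$, then its reflection exchanges the two sides, and $\Omega_\fs$ contains both. Otherwise $\lambda'$ is regular for $L$. Let $f$ be one of the extremal functions, with weight in the relative interior of $\cF'$. By (B), $\ol Z_f=U'\times Z^\flat$, where $Z^\flat$ is a toric variety of dimension $\dim F$ with weight cone $\cK(Z)+F'_\R$. The projection $y^\flat$ of $y$ is a smooth point fixed by $S'$, and its $T$-orbit has dimension $\dim F'$. The torus $S'$ acts nontrivially on $Z^\flat$, so it has exactly one nonzero weight on $T_{y^\flat}Z^\flat$.

As $S'$-modules, $\fu'\oplus T_{y^\flat}Z^\flat\cong T_yZ\cong T_xZ=(\fg/\fh)^\fs$. Taking traces shows that the nonzero weight is $-\beta$; in particular $\beta\neq0$. Some $T$-eigenfunction on $Z^\flat$ has a differential at $y^\flat$ that is nonzero on this weight line. Its weight restricts to $\beta$ on $\fs'$. So $\cK(Z)+F'_\R$ contains the required side.
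\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:param}]
We first construct the chain. Let $\fs\ne\ft_H$ be admissible. The orbit $B_Lx$ does not have maximal rank in $Z_\fs$. Raising it step by step to the open orbit, we pass an orbit whose rank is one less than the maximum. So some point $lx\in Z_\fs$ is fixed by a torus $S'\supset S$ with $\dim S'=\dim S+1$, and the component of $X^{S'}$ through $lx$ satisfies the equality in Lemma~\ref{lem:fixed}(2). The torus $l^{-1}S'l$ lies in $H\cap L$, so it is conjugate under $H\cap L$ to a subtorus of $T_H$. That subtorus contains $S$ and is admissible. Repeating this gives a chain as in Algorithm~\ref{alg}.

By Lemma~\ref{lem:start}, $\lambda_0\in\Omega_{\ft_H}$. Suppose that $\lambda_{i-1}\in\Omega_{\fs_{i-1}}$ is generic and that $\Pi_{i-1}$ is the set of roots whose coroots are positive on it. Choose a generic real $\lambda_i\in\fs_i^\perp$ near $\lambda_{i-1}$ whose restriction to $\fs_{i-1}$ is a positive multiple of $\beta_i$. By Lemma~\ref{lem:step}, $\lambda_i\in\Omega_{\fs_i}$. The coroots that vanish on $\lambda_{i-1}$ are those in $\fs_{i-1}$, so $\Pi_i$ is the set of roots whose coroots are positive on $\lambda_i$. Hence $w$ exists, and $w\lambda_k$ is dominant. By \eqref{eq:label}, $\Lambda_\fs$ is the label of an orbit.

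Conversely, every orbit is $W$-conjugate to an orbit $Y$ with $\fs_Y\subseteq\ft_H$ and $\psi_Y=[1]$. Such a $Y$ meets $Z_{\fs_Y}$, so $\fs_Y$ is admissible. By Lemma~\ref{lem:cone}(1), all such orbits with a given $\fs_Y$ are conjugate under $W_L$. Two pairs $(\fs,[1])$ and $(\fs',[1])$ are $W$-conjugate exactly when $\fs$ and $\fs'$ are $W_H$-conjugate, because every element of $W_H$ is induced by an element of $W$. So the set of labels of orbits is $\cL$, the union is disjoint, and it is independent of all choices. The map is equivariant by Lemma~\ref{lem:action} and injective by Corollary~\ref{cor:inj}. The group $W_\fs$ is the stabilizer of $\Lambda_\fs$.
\end{proof}

\subsection{Cayley Edges}\label{sec: cayley}

By (A) and the remark after Corollary~\ref{cor:inj}, a simple root $\alpha$ is real for $Y$ exactly when $Y$ is the open orbit of $P_\alpha Y$ and the type is $\mathsf T$ or $\mathsf N$. Assume that this is the case. Let $Y_+$ and $Y_-=s_\alpha Y_+$ be the closed orbits, which coincide in type $\mathsf N$. Put $S=S_Y$, $F=F_Y$ and $O=Y^S$, and let $Z\supseteq O$ be the component of $X^S$.

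The root $\alpha$ is a simple root of $L$, so every $B$-orbit in $P_\alpha Y$ meets $Z$. Hence $O$ has the same type in $Z$ as $Y$ has in $X$, and $F_{Y_\pm}$ are hyperplanes in $F$.

\begin{Lemma}\label{lem:restrict}
The map $\varphi_Y$ restricts to $\varphi_{Y_\pm}$, and $\psi_{Y_\pm}$ restricts to $\psi_Y$.
\end{Lemma}

\begin{proof}
The second claim follows from \eqref{eq:star}. Let $\mathcal T$ be the vector bundle of covectors over $P_\alpha Y$ whose moment vanishes on the nilradical of $\operatorname{Lie}P_\alpha$. The closure of $\cN_Y$ in $\mathcal T$ is $B$-stable and has codimension at most one. It is not $P_\alpha$-stable, since $\alpha^\vee$ does not vanish on $F$. So its translates under $P_\alpha$, whose union is closed, cover $\mathcal T$. Thus each $\xi\in\cN_{Y_\pm}(\lambda)$ is $P_\alpha$-conjugate to a limit point of $\cN_Y$, whose moment lies in $\lambda+\fu$ or $s_\alpha\lambda+\fu$. Since $\varphi_Y\circ s_\alpha=\varphi_Y$, we get $\pi(\xi)=\varphi_Y(\lambda)$.
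\end{proof}

Call a facet of $\cD_Y$ an \emph{$\alpha$-facet} if its inward normal is positive on $\alpha$. There is at least one, because a ray in the direction $-\alpha$ must leave $\cD_Y$. We will use the following observation twice:
\begin{equation}\label{eq:obs}
\text{if $\delta$ is a positive real root and $\delta^\vee$ vanishes on an $\alpha$-facet, then $\delta=\alpha$.}
\end{equation}
Indeed, $\delta$ and $\alpha$ are then both simple in the system of real roots, and $\pair{\alpha}{\delta^\vee}>0$.

\begin{Lemma}\label{lem:facet}
The $\alpha$-walls of $Y$ are $F_{Y_+}$ and $F_{Y_-}$.
\end{Lemma}

\begin{proof}
Since $F_{Y_-}=s_\alpha F_{Y_+}$, it suffices to show that every $\alpha$-facet lies in one of these two hyperplanes. Let $\lambda$ be a rational point in the relative interior of the facet, chosen so that every coroot that vanishes on $\lambda$ vanishes on the facet. By Lemma~\ref{lem:cone}(3) we may assume that $\lambda$ is the weight of an eigenfunction $f$ on $\ol O$. Apply Lemma~\ref{lem:sl2}(2) in $Z$.

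Suppose that $\pair{\lambda}{\alpha^\vee}>0$ and $\lambda-\alpha\in\cK(O)$. By \eqref{eq:obs}, all positive real coroots are positive on $\lambda$. The convex cone $\cK(O)$ contains $\cD_Y$ and $\lambda-\alpha$, so it contains generic vectors beyond the facet that are arbitrarily close to $\lambda$. They lie in $R_Y$ by Lemma~\ref{lem:KN}, hence in $\cD_Y$. This is a contradiction.

So $f$ is nonzero on $Y_+\cap Z$ or $Y_-\cap Z$, and $\lambda\in F_{Y_+}\cup F_{Y_-}$. Such points $\lambda$ are dense in the facet.
\end{proof}

\begin{Lemma}\label{lem:unique}
If a Cayley edge marked $\alpha$ goes from the label of $Y'$ to the label of $Y$, then $Y'=Y_+$ or $Y'=Y_-$.
\end{Lemma}

\begin{proof}
Replacing $Y'$ by $s_\alpha Y'$ if necessary, we may assume that $F'=F_{Y'}$ is spanned by an $\alpha$-facet. By Lemma~\ref{lem:facet} we may assume that $F'=F_{Y_+}$. By Lemma~\ref{lem:restrict} and \eqref{eq:star}, the orbits $Y'$ and $Y_+$ have the same $\varphi$, and both meet $Z$. Suppose that they differ. By Proposition~\ref{prop:packet}, $Y'=s_\delta Y_+$ for a positive root $\delta$ of $L$ whose coroot vanishes on $F'$. By \eqref{eq:obs}, it is enough to show that $\delta$ is real for $Y$.

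Choose a point $\lambda'$ of the facet that is generic in $F'$, and a generic $\lambda\in\cD_Y$ close to it. Let $u\in W_L$ make $u\lambda$ dominant for $L$. Then $uY=Y_Z$ by Lemma~\ref{lem:cone}(1). The vector $u\lambda'$ is dominant for $L$ and lies on exactly one wall. So one of the roots $\pm u\delta$ is a simple root $\delta_1$ of $L$.

The reflection $s_{\delta_1}$ exchanges the distinct orbits $uY_+$ and $uY'$, and $\delta_1^\vee$ vanishes on $uF'$. By Lemma~\ref{lem:sl2}(1), the type of $\delta_1$ in $Z$ is not $\mathsf U$. So $\delta_1$ raises $uY_+\cap Z$ in type $\mathsf T$ to a $B_L$-orbit $O_1$ of maximal rank.

Apply Lemma~\ref{lem:arc} to $uY_+$ and $u\lambda'$. It gives an eigenfunction on $\ol Z$ that is nonzero on $uY_+\cap Z$, hence on $O_1$, and whose weight is positive on every simple coroot of $L$ other than $\delta_1^\vee$. By Lemma~\ref{lem:sl2}(1), none of the corresponding roots raises $O_1$. Neither does $\delta_1$. So $O_1$ is open in $Z$, and $s_{\delta_1}$ fixes $Y_Z$. Thus $s_\delta Y=Y$, as required.
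\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak} and Corollary~\ref{cor:W}]
By Lemmas~\ref{lem:restrict}, \ref{lem:facet} and~\ref{lem:unique}, the Cayley edges are exactly the covering relations of types $\mathsf T$ and $\mathsf N$. By (A), type $\mathsf N$ is the case in which $s_\alpha$ fixes the lower orbit. The remaining pairs of orbits exchanged by $s_\alpha$ are the covering relations of type $\mathsf U$, and these are the plain edges.

By (C), the open orbit has $(F,\varphi)=(\fa^*,[1])$. Let $Y$ be any orbit with this pair. By Lemma~\ref{lem:arc}, $f_\gamma$ is nonzero on $Y$ for $\gamma$ in the interior of $C$. As $Y$ has maximal rank, a simple root $\alpha$ could raise it only in type $\mathsf U$. Lemma~\ref{lem:sl2}(1) would then give first $\pair{\gamma}{\alpha^\vee}>0$ and then $f_\gamma|_Y=0$. So $Y=X_0$.

Every edge changes the dimension by one, and every orbit can be raised step by step to $X_0$. So the codimension equals the distance to $\Lambda_{\rm open}$, and the shortest paths are exactly the maximal chains.
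\end{proof}

\subsection{Packets}\label{sec: packets}

A \emph{packet} is the set of all orbits with a given pair $(F,\varphi)$. The real roots, the cone $\cD$ and the $\alpha$-walls of a label depend only on this pair, and their definitions involve only $W_X$ and $C$. For symmetric spaces, packets correspond to the twisted involutions in the image of the Richardson--Springer map \cite{RS90}. The following theorem extends that picture to every spherical homogeneous space.

\begin{Theorem}\label{thm:packets}
\leavevmode
\begin{enumerate}
\item The pairs $(F_Y,\varphi_Y)$ form the smallest $W$-stable set of pairs that contains $(\fa^*,[1])$ and is closed under restriction to $\alpha$-walls.
\item Each packet is a single orbit of the group of elements of $W$ that fix $F$ pointwise.
\item Two orbits, with $\varphi_Y=[w]$ and $\varphi_{Y'}=[w']$, are $W$-conjugate if and only if $wF_Y$ and $w'F_{Y'}$ are $W_X$-conjugate. Each of these subspaces is $W_X$-conjugate to the span of a face of $C$.
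\item Suppose that $\alpha^\vee$ vanishes on no $\alpha$-wall, for every simple root $\alpha$ and every pair in (1). Then each packet is a single orbit, and $\psi$ may be omitted from the labels and from Definition~\ref{def:graph}.
\end{enumerate}
\end{Theorem}

\begin{proof}
Part (1) follows from Theorem~\ref{thm:weak} and Lemmas~\ref{lem:restrict} and~\ref{lem:facet}. Part (2) follows from Proposition~\ref{prop:packet} with $S$ trivial, together with the equivariance of labels.

In (3), the $W_X$-class of $wF_Y$ depends only on the $W$-orbit of $Y$. If the classes of $Y$ and $Y'$ agree, we can translate both orbits so that they have the same pair $(F,[1])$, and then apply (2). The claim about faces follows from Lemmas~\ref{lem:KN} and~\ref{lem:arc}.

For (4), take a packet with more than one element. After translating it by $W$, we may assume that the pointwise stabilizer of $F$ is generated by simple reflections. By (2), one of these reflections $s_\alpha$ moves an orbit $Y'$ of the packet. Since $\alpha^\vee$ vanishes on $F$, the type is not $\mathsf U$, by Lemma~\ref{lem:sl2}(1). So $\alpha$ raises $Y'$ in type $\mathsf T$, and $F$ is an $\alpha$-wall on which $\alpha^\vee$ vanishes. This contradicts the hypothesis. Finally, when packets are single orbits, the conditions on $F'$ and $\varphi'$ in Definition~\ref{def:graph} already single out $Y_\pm$, by Lemmas~\ref{lem:restrict} and~\ref{lem:facet}.
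\end{proof}

\begin{Remark}
The map $\psi$ cannot be omitted in general. For $\mathrm{SL}_2/T$, the two closed orbits have the same pair $(F,\varphi)$, with $F=0$, and they are distinguished by $\psi=\pm1$.
\end{Remark}

\end{document}
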